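# The optimal convergence rate in mean field control with regular non-convex costs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the uniform rate at which the value of the $N$-particle control problem on the torus converges to the value of the mean field control problem, when the costs are regular but not convex. For smooth costs the rate is $(\log N)/N$. For costs that are Lipschitz and semiconcave in $H^{-s}$ it is $N^{-(2s+2)/(2s+d+4)}$. Both rates are attained in every dimension. This answers a question of Chaintron and Daudin, and shows that the rate $N^{-1/2}$ of Daudin, Delarue and Jackson is not optimal in any dimension. The proof uses feedback changes of measure and a verification argument, as Dupuis, Spiliopoulos and Wang do for importance sampling of multiscale diffusions.

## 1. Introduction

### 1.1 Setting

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^d$, with normalized Lebesgue measure $\mathrm{Leb}$. Let $\mathcal P$ be the set of probability measures on $\mathbb T$. The norm of $H^r(\mathbb T)$ is given by $\|\rho\|_r^2=\sum_k(1+|k|^2)^r|\hat\rho(k)|^2$. Given a Hamiltonian $H$, put $L(x,a)=\sup_p\{-a\cdot p-H(x,p)\}$.

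The particles solve $dX^i_t=\alpha^i_t\,dt+\sqrt2\,dW^i_t$ with $X^i_{t_0}=x^i$. The $W^i$ are independent Brownian motions. The controls are square integrable and progressively measurable for the joint filtration. With $\mu_t=\frac1N\sum_i\delta_{X^i_t}$, set

$$V^N(t_0,\mathbf x)=\inf_\alpha\mathbb E\Big[\int_{t_0}^T\Big(\frac1N\sum_iL(X^i_t,\alpha^i_t)+F(\mu_t)\Big)dt+G(\mu_T)\Big].$$

The mean field value is

$$U(t_0,m_0)=\inf_{(m,a)}\Big\{\int_{t_0}^T\Big(\int L(x,a_t(x))\,m_t(dx)+F(m_t)\Big)dt+G(m_T)\Big\}.$$

Here $m\in C([t_0,T];\mathcal P)$ and $a\in L^2(m_t\,dt)$ satisfy

$$\partial_tm=\Delta m-\operatorname{div}(am),\qquad m_{t_0}=m_0.\tag{1}$$

We write $m_{\mathbf x}=\frac1N\sum_i\delta_{x^i}$ and fix $s>d/2+1$. The hypotheses, with positive constants $\theta,\Theta,C_0$, are as follows.

* **(H)** $H\in C^\infty(\mathbb T\times\mathbb R^d)$, $\ \theta\le D^2_{pp}H\le\Theta$, and $|D_xH|\le\Theta(1+|p|)$.
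* **(A)** $F$ and $G$ are $C_0$-Lipschitz for $\|\cdot\|_{-s}$. The functions $F-\frac{C_0}2\|\cdot\|_{-s}^2$ and $G-\frac{C_0}2\|\cdot\|_{-s}^2$ are concave on $\mathcal P$.
* **(B)** The functions $F+\frac{C_0}2\|\cdot\|_{-s}^2$ and $G+\frac{C_0}2\|\cdot\|_{-s}^2$ are convex on $\mathcal P$.

Conditions (H) and (A) describe the "$H^{-s}$-regular case" of [8], except that we take $H$ smooth and allow $s>d/2+1$ in place of $s>d/2+2$.

Conditions (A) and (B) both hold if the first and second linear derivatives of $F$ and $G$ are bounded in $H^s$ and $H^s\otimes H^s$. In particular they hold for smooth costs. No smallness of $C_0$ or $T$ is assumed.

### 1.2 Previous results

When $U$ is smooth, as it is for smooth convex costs, the rate is $1/N$ [12]. Without convexity, optimizers need not be unique and $U$ need not be differentiable. The first algebraic rate in that case is due to Cardaliaguet, Daudin, Jackson and Souganidis [4].

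In the $H^{-s}$-regular case, Daudin, Delarue and Jackson [8, Theorem 2.7] proved

$$-C/N\le U(t_0,m_{\mathbf x})-V^N(t_0,\mathbf x)\le CN^{-1/2},$$

and conjectured that $N^{-1/2}$ is optimal. For smooth data, Cardaliaguet, Jackson, Mimikos-Stamatopoulos and Souganidis [5] obtained the rate $1/N$ locally, in the region where the optimizer is unique and stable.

Munoz [13] found the optimal rates for costs that are only Lipschitz in the 1-Wasserstein distance. His results improve the upper bound above to $CN^{-4/7}$ when $d=1$. They do not improve it when $d\ge2$. To my knowledge, these were the best global bounds even for $C^\infty$ costs.

The finite-dimensional analogue of the problem is vanishing viscosity. There the sharp rate $\varepsilon|\log\varepsilon|$ was proved by Chaintron and Daudin [6] and by Cirant and Goffi [7]. Chaintron and Daudin [6, §1.3] observed that the rate in the $H^{-s}$-regular case "could be better than $N^{-1/2}$ but not better than $N^{-1}\log(N)$". They left the mean field problem open.

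### 1.3 New results

**Theorem 1 (smooth costs).** Assume (H), (A) and (B). There is $C$ such that, for all $N\ge2$, $t_0$ and $\mathbf x$,

$$-\frac CN\le U(t_0,m_{\mathbf x})-V^N(t_0,\mathbf x)\le C\,\frac{\log N}N.$$

**Theorem 2 (the $H^{-s}$-regular case).** Assume (H) and (A). There is $C$ such that, for all $N$, $t_0$ and $\mathbf x$,

$$-\frac CN\le U(t_0,m_{\mathbf x})-V^N(t_0,\mathbf x)\le CN^{-\gamma},\qquad\gamma=\frac{2s+2}{2s+d+4}.$$

**Theorem 3 (sharpness).** Let $H=|p|^2$, $d\ge1$ and $T>0$.

(a) There is a smooth $G$ such that, with $F=0$ and $\mathbf x=(0,\dots,0)$, for all large $N$,
$$U(0,m_{\mathbf x})-V^N(0,\mathbf x)\ge\frac{\log N}{2N}-\frac CN.$$

(b) For each $s>d/2+1$ there is a concave $H^{-s}$-Lipschitz $F$ such that, with $G=0$,
$$\liminf_{N\to\infty}N^\gamma\sup_{\mathbf x}\big(U(0,m_{\mathbf x})-V^N(0,\mathbf x)\big)>0.$$

We always have $\gamma>1/2$, and $\gamma>5/8>4/7$ when $d=1$. Section 4 also gives two consequences of the proof of Theorem 1. One describes nearly optimal controls, and the other concerns importance sampling.

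### 1.4 Method and credit

Dupuis, Spiliopoulos and Wang [10] bound a prelimit control problem from below as follows. A smooth subsolution of the limit equation generates a feedback change of measure, and a verification argument leaves a perfect square. Their key point is that the feedback must be corrected by solving an auxiliary problem for the fast variables.

We use a verification argument of this kind. Our auxiliary problems resemble their correction, with the high frequencies of $\mu$ as the fast variables. For Theorem 1, the auxiliary problem pins finitely many slow coordinates and optimizes over the rest. For Theorem 2, an adapted corrector absorbs the fast time oscillations of the running cost. In both cases the feedback is chosen after the noise is revealed. The perfect square pays for this anticipation, up to the entropy of the family of feedbacks.

Several other ideas are borrowed:

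* mixing the changes of measure of several subsolutions, from Dupuis and Wang [11];
* Gaussian mixtures of exponential martingales, as in [9];
* finite-dimensional reduction, as in Bolthausen's work on degenerate Laplace asymptotics [2];
* stabilization by quantized feedback, as in [14].

Pathwise comparison with an anticipating mean field competitor is also used by Munoz [13], with a different construction. His exponent $4/7$ is the formal value of $\gamma$ at $s=d=1$.

## 2. Linear costs and duality

Fix $t_0<T$ and $m_0$. Time integrals run over $[t_0,T]$ unless indicated otherwise, and $L^2H^r$ means $L^2(t_0,T;H^r)$. Constants never depend on $t_0$, $m_0$, $N$ or the control.

Put $\sigma=s-1>d/2$. Then $H^\sigma$ is an algebra embedded in $C(\mathbb T)$. Hence finite measures embed in $H^{-\sigma}$, and $\|b\rho\|_{-\sigma}\le C\|b\|_\sigma\|\rho\|_{-\sigma}$.

Consider the Hilbert space $\mathcal E=L^2H^{-s}\times H^{-s}$ and its dual $\mathcal E^*=L^2H^s\times H^s$. Both norms are written $\|\cdot\|$. The map $m\mapsto(m,m_T)$ identifies $\mathcal K=C([t_0,T];\mathcal P)$ with a bounded convex subset of $\mathcal E$. For $\xi=(f,g)\in\mathcal E^*$ and $m\in\mathcal K$, write

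$$\langle\xi,m\rangle=\int\langle f_t,m_t\rangle\,dt+\langle g,m_T\rangle,\qquad\mathcal F(m)=\int F(m_t)\,dt+G(m_T).$$

The functional $\mathcal F$ is $R_0$-Lipschitz on $\mathcal K$, with $R_0=C_0\sqrt{1+T}$.

Let $A(m)$ be the infimum of $\iint L(x,a)\,dm_t\,dt$ over the drifts $a$ satisfying (1). Set $A(m)=+\infty$ if there is no such drift or if $m\notin\mathcal K$.

It is standard that $A$ is convex and has compact sublevel sets in $C([t_0,T];\mathcal P)$, hence in $\mathcal E$. Indeed, the action is convex and lower semicontinuous in $(m,am)$, and bounded action gives equicontinuity in time. With $J=A+\mathcal F$, we therefore have $U:=U(t_0,m_0)=\min J$.

Let $\mathcal H$ be the space of $\varphi\in C([t_0,T];H^s)$ with $\partial_t\varphi+\Delta\varphi\in L^2H^s$. It is a Hilbert space with squared norm $\|\varphi_T\|_s^2+\|\partial_t\varphi+\Delta\varphi\|_{L^2H^s}^2$. By Duhamel's formula, this norm controls $\sup_t\|\varphi_t\|_s$, and so $\|D\varphi\|_\infty$. Fourier truncations converge in $\mathcal H$. Elements of $\mathcal H$ may therefore be used as test functions in (1) and in Itô's formula.

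**Lemma 4.** For $\xi=(f,g)$ with $\|\xi\|\le R$, there is a solution $\varphi=\varphi^\xi\in\mathcal H$ of

$$-\partial_t\varphi-\Delta\varphi+H(x,D\varphi)=f,\qquad\varphi_T=g.$$

With $b^\xi=-D_pH(\cdot,D\varphi)$, it satisfies

$$\sup_t\|\varphi_t\|_s+\|\varphi\|_{L^2H^{s+1}}+\|\partial_t\varphi+\Delta\varphi\|_{L^2H^s}+\sup_t\|b^\xi_t\|_\sigma\le C_R.$$

*Proof.* First let $\xi$ be smooth. The maximum principle, applied to directional derivatives of $\varphi$, gives

$$\|D\varphi_t\|_\infty\le\|Dg\|_\infty+\int_t^T\big(\|Df_\tau\|_\infty+\Theta(1+\|D\varphi_\tau\|_\infty)\big)d\tau.$$

So $\|D\varphi\|_\infty\le C_R$, and the classical solution exists on the whole interval. Moser's composition estimate gives $\|H(\cdot,D\varphi)\|_r\le C_R(1+\|\varphi\|_{r+1})$ for $r=s-1$ and $r=s$, and likewise for $D_pH$. We also have the energy inequality

$$-\tfrac12\tfrac d{dt}\|\varphi\|_s^2+\|D\varphi\|_s^2\le\|f\|_s\|\varphi\|_s+\|H(\cdot,D\varphi)\|_{s-1}\|\varphi\|_{s+1}.$$

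Young's and Gronwall's inequalities bound the first two terms in the statement. The other two then follow from Moser's estimate.

Two such solutions satisfy $\|H(\cdot,D\varphi)-H(\cdot,D\varphi')\|_{s-1}\le C_R\|\varphi-\varphi'\|_s$. The same energy inequality shows that $\xi\mapsto\varphi^\xi$ is Lipschitz from the ball into $C([t_0,T];H^s)$. The general case follows by density. ∎

If $a=-D_pH(x,p)$, then for every $q$,

$$L(x,a)+a\cdot q+H(x,q)=H(x,q)-H(x,p)-D_pH(x,p)\cdot(q-p)\ge\tfrac\theta2|q-p|^2.\tag{2}$$

Put $v(\xi)=\langle\varphi^\xi_{t_0},m_0\rangle$. Testing (1) with $\varphi^\xi$ gives

$$\iint L(x,a)\,dm_t\,dt+\langle\xi,m\rangle=v(\xi)+\iint\big(L(x,a)+a\cdot D\varphi^\xi+H(x,D\varphi^\xi)\big)\,dm_t\,dt.$$

By (2), the last integrand vanishes at $a=b^\xi$ and is at least $\frac\theta{2\Theta^2}|a-b^\xi|^2$. Hence

$$v(\xi)=\min_m\{A(m)+\langle\xi,m\rangle\}.\tag{3}$$

The only minimizer is the solution $m^\xi$ of (1) with the bounded drift $b^\xi$.

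**Lemma 5.** Let $\Psi$ be convex and continuous on $\mathcal E$. Then $A+\Psi$ has a minimizer, and every minimizer $m$ equals $m^\xi$ for some $\xi\in\partial\Psi(m)$.

The same holds if $\Psi$ is only defined on $\mathcal K$ and is convex and $R$-Lipschitz there. In that case $\|\xi\|\le R$, and $\Psi(\nu)\ge\Psi(m)+\langle\xi,\nu-m\rangle$ for all $\nu\in\mathcal K$.

*Proof.* Existence follows from compactness. The Moreau–Rockafellar sum rule gives $\xi\in\partial\Psi(m)$ with $-\xi\in\partial A(m)$. So $m$ attains the minimum in (3). In the second case, use the convex $R$-Lipschitz extension $e\mapsto\inf_{\nu\in\mathcal K}\{\Psi(\nu)+R\|e-\nu\|\}$. ∎

We record two known facts from [8], with short proofs.

**Lipschitz continuity of $U$.** Given $\nu\in\mathcal K$, apply Lemma 5 to $\Psi=R_0\|\cdot-\nu\|$. This gives $\|\xi\|\le R_0$ with $R_0\|m^\xi-\nu\|\le\langle\xi,m^\xi-\nu\rangle$. Therefore

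$$U(t_0,m_0)\le J(m^\xi)\le\mathcal F(\nu)+\langle\varphi^\xi_{t_0},m_0\rangle-\langle\xi,\nu\rangle.$$

Take $\nu$ optimal for another initial law $m_0'$, and use (3) for $m_0'$. We obtain

$$U(t_0,m_0)-U(t_0,m_0')\le\langle\varphi^\xi_{t_0},m_0-m_0'\rangle\le C\|m_0-m_0'\|_{-s}.\tag{4}$$

**The left inequalities in Theorems 1 and 2.** Let $m_0=m_{\mathbf x}$, and let $m$ minimize $J$. Then $m$ also minimizes $A+R_0\|\cdot-m\|$, so $m=m^\xi$ for some $\xi$.

Give every particle the feedback $b^\xi$. The particles are then independent, $\mathbb E\mu_t=m_t$, and the expected action is $A(m)$. Each Fourier coefficient of $\mu_t$ has variance at most $1/N$. By (A) and Jensen's inequality,

$$\mathbb EF(\mu_t)\le F(m_t)+\tfrac{C_0}2\mathbb E\|\mu_t-m_t\|_{-s}^2\le F(m_t)+C/N.$$

The same holds for $G$. Thus $V^N\le U+C/N$.

## 3. A pathwise verification inequality

In Sections 3–5, $m_0=m_{\mathbf x}$ and $\alpha$ is an arbitrary control. Define $p^i_t$ by $\alpha^i_t=-D_pH(X^i_t,p^i_t)$, so that $|p^i_t|\le C(1+|\alpha^i_t|)$. Put

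$$A^N=\frac1N\sum_i\int L(X^i_t,\alpha^i_t)\,dt,\qquad M_0=\frac{\sqrt2}N\sum_i\int p^i_t\cdot dW^i_t.$$

Then $\mathbb EM_0=0$. For $\varphi\in\mathcal H$, define path by path

$$Q(\varphi)=\frac1N\sum_i\int|D\varphi_t(X^i_t)-p^i_t|^2\,dt,$$

$$M(\varphi)=\langle\varphi_T,\mu_T\rangle-\langle\varphi_{t_0},m_0\rangle-\int\Big(\langle\partial_t\varphi+\Delta\varphi,\mu_t\rangle+\frac1N\sum_i\alpha^i_t\cdot D\varphi_t(X^i_t)\Big)dt-M_0.$$

Fix $c=\theta/4$ and set

$$Y(\varphi)=-cN\big(M(\varphi)+cQ(\varphi)\big).$$

Almost surely, $Y$ is a continuous concave quadratic function on $\mathcal H$.

The equation for $\varphi^\xi$ and (2) give $A^N+\langle\xi,\mu\rangle-v(\xi)\ge M_0+M(\varphi^\xi)+2cQ(\varphi^\xi)$. Equivalently,

$$A^N+\langle\xi,\mu\rangle-v(\xi)\ \ge\ M_0-\frac{Y(\varphi^\xi)}{cN}+cQ(\varphi^\xi).\tag{5}$$

No stochastic calculus was used in this step. So (5) holds almost surely **for all $\xi$ simultaneously**, and $\xi$ may depend on the whole path.

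Now let $\varphi=\chi+\psi$, where $\psi\in\mathcal H$ is deterministic. Let $\chi$ be an adapted process with paths in $\mathcal H$, taking values in a fixed finite-dimensional space of trigonometric polynomials. Itô's formula gives

$$M(\varphi)=\frac{\sqrt2}N\sum_i\int\big(D\varphi_t(X^i_t)-p^i_t\big)\cdot dW^i_t.$$

The quadratic variation of $cNM(\varphi)$ is $2c^2NQ(\varphi)$. So $e^{Y(\varphi)}$ is a Girsanov exponential, and

$$\mathbb E\,e^{Y(\chi+\psi)}\le1.\tag{6}$$

## 4. Proof of Theorem 1

Let $K\ge1$ be an integer, and let $\Pi$ be the projection onto the Fourier modes $|k|\le K$. Define $P$ on $\mathcal E$ by applying $\Pi$ to both components, and then averaging the first component over each of $K^2$ equal subintervals of $[t_0,T]$. This is an orthogonal projection, and its rank depends only on $K$ and $d$. The slow variable is $P\mu$.

**Lemma 6.** There is a random variable $Z\ge0$ with $\mathbb EZ\le C/N$ such that, for all $\|\xi\|\le R$ and all $K$,

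$$\|\mu-m^\xi\|^2\le C_R\big(Q(\varphi^\xi)+Z\big),\qquad\|(1-P)(\mu-m^\xi)\|^2\le C_R\big(K^{-2}Q(\varphi^\xi)+Z\big).$$

The constant $C_R$ does not depend on $K$.

*Proof.* With $e_k(x)=e^{-\mathrm ik\cdot x}$, define $\zeta$ by

$$\hat\zeta_t(k)=\frac{\sqrt2}N\sum_i\int_{t_0}^te^{-|k|^2(t-\tau)}De_k(X^i_\tau)\cdot dW^i_\tau.$$

Itô's isometry gives $\mathbb E|\hat\zeta_t(k)|^2\le1/N$. Hence $Z=\int\|\zeta_t\|_{-\sigma}^2dt+\|\zeta_T\|_{-\sigma}^2$ has mean at most $C/N$.

Write $b=b^\xi$, $Q=Q(\varphi^\xi)$ and $r=\mu-m^\xi-\zeta$. By Itô's formula for $\hat\mu_t(k)$, we have $r_{t_0}=0$ and $\partial_tr=\Delta r-\operatorname{div}q$, where

$$q_t=\frac1N\sum_i\big(\alpha^i_t-b_t(X^i_t)\big)\delta_{X^i_t}+b_t\,(r_t+\zeta_t).$$

The total variation of $q_t$ is square integrable in time, so $q\in L^2H^{-\sigma}$. Duhamel's formula and the Cauchy–Schwarz inequality, applied to each mode, give

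$$\|r_t\|_{-\sigma}^2\le\frac12\int_{t_0}^t\|q_\tau\|_{-\sigma}^2d\tau.$$

Since $|\alpha^i-b(X^i)|\le\Theta|p^i-D\varphi^\xi(X^i)|$, Lemma 4 gives

$$\int_{t_0}^t\|q_\tau\|_{-\sigma}^2d\tau\le C_R\Big(Q+Z+\int_{t_0}^t\|r_\tau\|_{-\sigma}^2d\tau\Big).$$

By Gronwall's inequality,

$$\sup_t\|r_t\|_{-\sigma}^2+\int\|q_t\|_{-\sigma}^2dt\le C_R(Q+Z).$$

Since $\|\zeta\|^2\le Z$, this proves the first claim.

For the second claim, note that

$$\|(1-\Pi)r_t\|_{-s}\le K^{-1}\|r_t\|_{-\sigma},\qquad\|\partial_t\Pi r_t\|_{-s}\le K\|r_t\|_{-\sigma}+\|q_t\|_{-\sigma}.$$

Poincaré's inequality on time intervals of length at most $T/K^2$ now gives $\|(1-P)r\|^2\le C_RK^{-2}(Q+Z)$. Adding the contribution of $\zeta$ finishes the proof. ∎

**The auxiliary problem.** For $z\in P\mathcal K$, let $m_z$ minimize

$$m\mapsto J(m)+\tfrac{C_0}2\|Pm-z\|^2.$$

For $\nu\in\mathcal K$, put

$$\Psi_z(\nu)=\mathcal F(\nu)+\tfrac{C_0}2\|P\nu-z\|^2+\tfrac{C_0}2\|(1-P)(\nu-m_z)\|^2.$$

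This function differs from $\mathcal F+\frac{C_0}2\|\cdot\|^2$ by an affine function, so it is convex by (B). Its Lipschitz constant is at most $R_1=R_0+2C_0\operatorname{diam}\mathcal K$, which **does not depend on $K$**.

The last term of $\Psi_z$ is nonnegative and vanishes at $m_z$. So $m_z$ also minimizes $A+\Psi_z$. Lemma 5 gives $\xi_z$ with $\|\xi_z\|\le R_1$ and $m_z=m^{\xi_z}$. Combine the subgradient inequality with $v(\xi_z)=A(m_z)+\langle\xi_z,m_z\rangle$. For all $\nu\in\mathcal K$, this gives

$$\mathcal F(\nu)\ge J(m_z)+\langle\xi_z,\nu\rangle-v(\xi_z)-\tfrac{C_0}2\|P\nu-z\|^2-\tfrac{C_0}2\|(1-P)(\nu-m_z)\|^2.\tag{7}$$

**A polynomial family of feedbacks.** Fix $K$, independently of $N$, so that $C_0C_{R_1}K^{-2}\le c$, where $C_{R_1}$ comes from Lemma 6. Let $\mathcal Z$ be a maximal $N^{-1/2}$-separated subset of $P\mathcal K$. This bounded set lies in a space of fixed dimension, so $\log|\mathcal Z|\le C\log N$.

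Let $z(\nu)$ be the first point of $\mathcal Z$ nearest to $P\nu$. Write $Q_z=Q(\varphi^{\xi_z})$ and $Y_z=Y(\varphi^{\xi_z})$. For $z=z(\mu)$, inequality (7) and Lemma 6 give

$$\mathcal F(\mu)\ge J(m_z)+\langle\xi_z,\mu\rangle-v(\xi_z)-\tfrac c2Q_z-CZ-C/N.\tag{8}$$

By (6) and Jensen's inequality,

$$\mathbb E\,Y_{z(\mu)}\le\log\mathbb E\sum_{z\in\mathcal Z}e^{Y_z}\le\log|\mathcal Z|\le C\log N.\tag{9}$$

Add (5) and (8), and take expectations:

$$\mathbb E\big[A^N+\mathcal F(\mu)\big]\ge\mathbb E\big[J(m_{z(\mu)})+\tfrac c2Q_{z(\mu)}\big]-C\frac{\log N}N.\tag{10}$$

Since $J\ge U$ and $\alpha$ was arbitrary, Theorem 1 follows. ∎

### Two consequences

**Nearly optimal controls.** Suppose $\alpha$ has cost at most $V^N+\delta$. Combine (10), Lemma 6 and $V^N\le U+C/N$. With $z=z(\mu)$, we get

$$\mathbb E\Big[J(m_z)-U+\|\mu-m_z\|^2+\frac1N\sum_i\int|\alpha^i_t-b^{\xi_z}_t(X^i_t)|^2dt\Big]\le C\Big(\delta+\frac{\log N}N\Big).$$

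So all particles approximately follow one feedback, selected at random from a deterministic list of at most $N^C$ feedbacks. This requires neither uniqueness nor stability of the mean field optimizer.

**Importance sampling.** Let $H=|p|^2$, so that $L=|a|^2/4$. Let $\mu^0$ be the uncontrolled empirical flow. The Boué–Dupuis formula [3] states that, for bounded Borel $\Phi$,

$$-\tfrac1N\log\mathbb E\,e^{-N\Phi(\mu^0)}=\inf_\alpha\mathbb E\big[A^N+\Phi(\mu)\big].\tag{11}$$

To estimate $\mathbb Ee^{-N\mathcal F(\mu^0)}$, draw $z$ uniformly from $\mathcal Z$ and simulate independent particles with drift $b^{\xi_z}$. By Itô's formula and Girsanov's theorem, this law has density

$$\mathcal D=|\mathcal Z|^{-1}\sum_ze^{-N(\langle\xi_z,\mu^0\rangle-v(\xi_z))}$$

with respect to the uncontrolled law. *The unbiased estimator $e^{-N\mathcal F}/\mathcal D$ has relative second moment at most $N^C$.*

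Indeed, its second moment is at most $|\mathcal Z|\,\mathbb Ee^{-N\Phi(\mu^0)}$, where

$$\Phi(\nu)=2\mathcal F(\nu)-\langle\xi_{z(\nu)},\nu\rangle+v(\xi_{z(\nu)}).$$

Add (5) to twice (8) and use (9). The right side of (11) is then at least $2U-C(\log N)/N$. The mean of the estimator is $e^{-NV^N}\ge e^{-NU-C}$, which proves the claim. For schemes built from a given subsolution on Wasserstein space, see [1].

## 5. Proof of Theorem 2

Now put

$$K=N^{1/(2s+d+4)},\qquad\kappa=K^{d+2},\qquad\text{so that }\kappa/N=N^{-\gamma}.$$

Again $\Pi$ projects onto the modes $|k|\le K$. Let $E_K$ be its range on real functions. The dimension of $E_K$ is $n\le CK^d$.

Let $\Lambda$ be the Fourier multiplier $\lambda_k=\max(K,|k|)$. Give $\mathcal H$ the equivalent Hilbert norm

$$|\psi|_K^2=\|\Lambda^s\psi_T\|_0^2+\int\|\Lambda^s(-\partial_t+\Lambda^2)\psi_t\|_0^2\,dt.$$

**Lemma 7 (Gaussian mixture).** For every adapted $E_K$-valued process $\chi$ with paths in $\mathcal H$,

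$$\mathbb E\exp\Big(\sup_{\psi\in\mathcal H}\big\{Y(\chi+\psi)-\tfrac\kappa2|\psi|_K^2\big\}\Big)\le e^{C\kappa}.$$

*Proof.* Let $(u_k)$ be the real trigonometric orthonormal basis of $L^2(\mathbb T)$, so that $\|Du_k\|_\infty^2\le2\lambda_k^2$. Let $(h_l)$ be an orthonormal basis of $L^2(t_0,T)$. The functions

$$\lambda_k^{-s}e^{-\lambda_k^2(T-t)}u_k,\qquad\lambda_k^{-s}u_k\int_t^Te^{-\lambda_k^2(\tau-t)}h_l(\tau)\,d\tau$$

form an orthonormal basis $(\psi_j)$ of $(\mathcal H,|\cdot|_K)$. Parseval's identity in $l$ gives

$$\sum_j\int\|D\psi_j(t)\|_\infty^2dt\le(1+T)\sum_k\lambda_k^{-2s}\le CK^{d-2s}.$$

For $y\in\mathbb R^r$, set $\tilde Y(y)=Y(\chi+\sum_{j\le r}y_j\psi_j)$. This is a concave quadratic polynomial. Its Hessian $-\Gamma$ satisfies

$$\operatorname{tr}\Gamma=2c^2\sum_{j\le r}\sum_i\int|D\psi_j(t,X^i_t)|^2dt\le CNK^{d-2s}=C\kappa^2.$$

Let $\mathsf g$ be the centered Gaussian law on $\mathbb R^r$ with covariance $\kappa^{-1}\mathrm{Id}$. Completing the square gives

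$$\exp\Big(\max_y\{\tilde Y(y)-\tfrac\kappa2|y|^2\}\Big)=\det(\mathrm{Id}+\Gamma/\kappa)^{1/2}\int e^{\tilde Y}d\mathsf g\le e^{C\kappa}\int e^{\tilde Y}d\mathsf g.$$

By (6) and Tonelli's theorem, the last integral has mean at most 1. Let $r\to\infty$, using monotone convergence and the continuity of $Y$. ∎

The functions $\varphi^\xi$ are not bounded in $|\cdot|_K$ uniformly in $K$, because of their low modes. We remove these modes with an adapted corrector. The corrector solves the projected HJB equation *forward* in time. This evolution is unstable, so we stabilize it with quantized inputs.

**Lemma 8 (adapted corrector).** Let $f$ be a progressively measurable process with $\|f_t\|_s\le R$. There are countably many adapted $E_K$-valued processes $\chi^z$ with paths in $\mathcal H$, and deterministic numbers $\ell(z)$ with $\sum_ze^{-\ell(z)}\le1$, with the following property.

For every $\omega$ and every $(f',g)\in\mathcal E^*$ of norm at most $R$, there is a label $z$ such that $\varphi=\varphi^{(f(\omega)+f',g)}$ satisfies

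$$\kappa\,|\varphi-\chi^z(\omega)|_K^2+\ell(z)\le C_R\,\kappa\beta,\qquad\beta:=1+K^{2s}\|f'\|_{L^2H^s}^2.$$

*Proof.* Constants may depend on $R$.

*Step 1: the projected equation.* By Lemma 4, the gradients of all these $\varphi$ take values in a fixed ball. Let $\tilde H(x,p)=H(x,\pi(p))$, where $\pi$ is the projection onto that ball. For $u\in E_K$, put

$$B(u)=-\Delta u+\Pi\tilde H(\cdot,Du).$$

This map is $C_1K^2$-Lipschitz for $\|\cdot\|_0$, for some $C_1\ge1$. We have

$$\partial_t\Pi\varphi=B(\Pi\varphi)-\Pi f+w,\qquad w=\Pi\big[\tilde H(\cdot,D\varphi)-\tilde H(\cdot,D\Pi\varphi)-f'\big].$$

Since $\|D(1-\Pi)\varphi_t\|_0\le K^{-s}\|\varphi_t\|_{s+1}$, Lemma 4 gives

$$\int\|w_t\|_0^2\,dt\le CK^{-2s}\beta.\tag{12}$$

*Step 2: the family.* Let $\tau=1/(8C_1K^2)$ and $t_j=t_0+j\tau$. Cut $[t_0,T]$ into the intervals $I_j=[t_j,\min(t_{j+1},T)]$, for $0\le j<j_*$. Then $j_*\le CK^2$.

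Let $\varepsilon=K^{-s-2}$. In an $L^2$-orthonormal basis of $E_K$, consider the lattice $\mathbb L=(\varepsilon/\sqrt n)\mathbb Z^n$. Every point of $E_K$ lies within $\varepsilon$ of $\mathbb L$.

Fix $C_2$ with $\|\varphi_{t_0}\|_0+1\le C_2$ for all the functions $\varphi$ considered. A label is a tuple $z=(\bar y,y_0,\dots,y_{j_*-1})$ of lattice points with $\|\bar y\|_0\le C_2$. Define $\chi^z$ by

$$\chi^z_{t_0}=\bar y,\qquad\partial_t\chi^z=B(\chi^z)-\Pi f_t+y_j/\tau\quad\text{on }I_j.$$

This is a globally Lipschitz ODE. For each fixed $z$, its solution is adapted. Put

$$\ell(z)=\frac n{\varepsilon^2}\sum_j\|y_j\|_0^2+C_3\kappa.$$

There are at most $(1+2C_2\sqrt n/\varepsilon)^n\le e^{C\kappa}$ choices of $\bar y$. Also $\sum_{y\in\mathbb L}e^{-n\|y\|_0^2/\varepsilon^2}\le2^n$ and $nj_*\le C\kappa$. So $\sum_ze^{-\ell(z)}\le1$ when $C_3$ is large enough.

*Step 3: choice of the label.* Fix $\omega$ and $\varphi$, and write $e=\Pi\varphi-\chi^z$. Choose $\bar y$ within $\varepsilon$ of $\Pi\varphi_{t_0}$. Then choose $y_j$ successively, within $\varepsilon$ of $e(t_j)$. This is possible because $e(t_j)$ depends only on the earlier choices. On $I_j$,

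$$\partial_te=B(\Pi\varphi)-B(\chi^z)-y_j/\tau+w.\tag{13}$$

Put $a_j=\varepsilon+\int_{I_j}\|w\|_0\,dt$ and $S_j=\sup_{I_j}\|e\|_0$. Integrating (13) gives

$$S_j\le\|e(t_j)\|_0+a_j+S_j/8.$$

For $j+1<j_*$, it also gives

$$\|e(t_{j+1})\|_0\le a_j+S_j/8\le\tfrac17\|e(t_j)\|_0+\tfrac87a_j.$$

We have $\|e(t_0)\|_0\le\varepsilon$. Squaring, summing and using (12), we obtain

$$\sum_j\big(S_j^2+\|y_j\|_0^2\big)\le C\sum_ja_j^2\le C\Big(j_*\varepsilon^2+\tau\int\|w\|_0^2dt\Big)\le CK^{-2s-2}\beta.$$

In particular, $\ell(z)\le CnK^2\beta+C_3\kappa\le C\kappa\beta$.

On $E_K$ we have $\Lambda=K$. So (13) gives

$$|e|_K^2\le CK^{2s}\Big((1+\tau K^4)\sum_j\big(S_j^2+\|y_j\|_0^2\big)+\int\|w\|_0^2dt\Big)\le C\beta.$$

On the remaining modes $\Lambda^2=-\Delta$, so $|(1-\Pi)\varphi|_K\le C$ by Lemma 4. Since $\varphi-\chi^z=e+(1-\Pi)\varphi$, the lemma follows. ∎

**Conclusion of the proof.** Extend $F-\frac{C_0}2\|\cdot\|_{-s}^2$ to a concave Lipschitz function on $H^{-s}$. Its supergradient of least norm is a Borel map, being the pointwise limit of the Yosida approximations. This yields a bounded Borel map $\mathsf f:\mathcal P\to H^s$ with

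$$F(\nu')\le F(\nu)+\langle\mathsf f(\nu),\nu'-\nu\rangle+\tfrac{C_0}2\|\nu'-\nu\|_{-s}^2.$$

The process $f_t=\mathsf f(\mu_t)$ is progressively measurable.

Fix $\omega$, and define a convex continuous function on $\mathcal E$ by

$$\Psi(m)=\int\Big(\langle f_t,m_t-\mu_t\rangle+\tfrac{C_0}2\|m_t-\mu_t\|_{-s}^2\Big)dt+C_0\|m_T-\mu_T\|_{-s}.$$

Then $\mathcal F\le\mathcal F(\mu)+\Psi$ on $\mathcal K$. Lemma 5 gives $m=m^\xi$ with $\xi\in\partial\Psi(m)$. Thus $\xi=(f+f',g)$, where:

* $f'_t$ is the Riesz representative of $C_0(m_t-\mu_t)$;
* $\|g\|_s\le C_0$ and $\langle g,m_T-\mu_T\rangle=C_0\|m_T-\mu_T\|_{-s}$.

In particular, $(f',g)$ is bounded by a deterministic constant, and

$$\Psi(m)=\langle\xi,m-\mu\rangle-\frac1{2C_0}\|f'\|_{L^2H^s}^2.$$

Therefore

$$U\le A(m)+\mathcal F(\mu)+\Psi(m)=\mathcal F(\mu)+v(\xi)-\langle\xi,\mu\rangle-\frac1{2C_0}\|f'\|_{L^2H^s}^2.\tag{14}$$

Take the family given by Lemma 8 for $f$, and set

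$$S=\sup_z\sup_{\psi\in\mathcal H}\big\{Y(\chi^z+\psi)-\tfrac\kappa2|\psi|_K^2-\ell(z)\big\}.$$

Summing Lemma 7 over $z$ with weights $e^{-\ell(z)}$ gives $\mathbb Ee^S\le e^{C\kappa}$. Hence $\mathbb ES^+\le C\kappa$.

By Lemma 8, $Y(\varphi^\xi)\le S+C\kappa\beta$. Insert this in (5), and use (14) and $\kappa K^{2s}/N=K^{-2}$:

$$A^N+\mathcal F(\mu)\ge U+M_0-\frac{S^++C\kappa}{cN}+\Big(\frac1{2C_0}-\frac C{K^2}\Big)\|f'\|_{L^2H^s}^2.$$

For large $N$ the last term is nonnegative and can be dropped. The resulting inequality does not involve $\xi$, so no measurable choice of $\xi$ is needed. Taking expectations and then the infimum over $\alpha$ gives

$$V^N\ge U-C\kappa/N=U-CN^{-\gamma}.$$

The finitely many remaining $N$ are covered by enlarging $C$, since $U$ and $V^N$ are uniformly bounded. ∎

## 6. Proof of Theorem 3

Here $t_0=0$, $H=|p|^2$ and $L=|a|^2/4$. As before, $\mu^0$ is the uncontrolled empirical flow.

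### (a) The logarithm

Let $h(x)=\sin x_1$ and $\Gamma(\lambda)=\log\mathbb Ee^{\lambda h(\sqrt2W_T)}$. Let $I\ge0$ be the Legendre transform of $\Gamma$. The law of $h(\sqrt2W_T)$ has support $[-1,1]$. So $\Gamma'$ is a diffeomorphism of $\mathbb R$ onto $(-1,1)$, and $I$ is smooth on $(-1,1)$.

Choose $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ on $[-\frac12,\frac12]$. Set

$$G(m)=-(\eta I)(\langle h,m\rangle).$$

This cost is smooth, and it satisfies (A) and (B) for every $s$.

For $m_0=\delta_0$ and $\xi=(0,-\lambda h)$, the Cole–Hopf formula gives $v(\xi)=-\Gamma(\lambda)$. Taking the supremum over $\lambda$ in (3) gives $A(m)\ge I(\langle h,m_T\rangle)$. Hence $U(0,\delta_0)\ge0$.

Let $\bar h=\langle h,\mu^0_T\rangle$. The interval $[-\frac12,\frac12]$ contains $\lfloor\sqrt N/4\rfloor$ disjoint open intervals $O_j$ of length $4/\sqrt N$. Choose $\lambda_j$ so that $\Gamma'(\lambda_j)$ is the midpoint of $O_j$.

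Define $d\mathbb P_j=e^{N(\lambda_j\bar h-\Gamma(\lambda_j))}d\mathbb P$. Under $\mathbb P_j$, the variable $\bar h$ has mean $\Gamma'(\lambda_j)$ and variance at most $1/N$. Also $e^{NI(\bar h)}\ge d\mathbb P_j/d\mathbb P$. By Chebyshev's inequality,

$$\mathbb Ee^{-NG(\mu^0_T)}\ge\sum_j\mathbb P_j(\bar h\in O_j)\ge\tfrac34\lfloor\sqrt N/4\rfloor.$$

By (11), $V^N(0,\mathbf x)\le-\frac{\log N}{2N}+\frac CN$. ∎

### (b) The exponent $\gamma$

Define

$$F(m)=\inf_{\|u\|_{s+2}\le1}\big\langle|Du|^2-\Delta u,\ m\big\rangle.$$

The functions $|Du|^2-\Delta u$ form a bounded subset of $H^s$. So $F$ is concave and $H^{-s}$-Lipschitz. Taking $u=0$ shows that $F\le0$.

*Step 1: $U(0,\mathrm{Leb})\ge0$.* For a smooth positive density $\rho$, integration by parts gives

$$F(\rho)\ge-\frac14\int\frac{|D\rho|^2}\rho.$$

Let $(m,a)$ solve (1) with $m_0=\mathrm{Leb}$. Put $\rho=e^{\varepsilon\Delta}m$ and $q=e^{\varepsilon\Delta}(am)$. Then $\rho$ is smooth in $x$ and positive, $\partial_t\rho=\Delta\rho-\operatorname{div}q$, and $\rho_0=1$. Jensen's inequality and $|q-D\rho|^2\ge0$ give

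$$\int\frac{|a|^2}4\,dm_t\ge\int\frac{|q|^2}{4\rho}\ge\frac12\frac d{dt}\int\rho\log\rho+\int\frac{|D\rho|^2}{4\rho}.$$

The entropy starts at zero and is nonnegative. So the action is at least $-\int F(\rho_t)\,dt$. Letting $\varepsilon\to0$ gives $J(m)\ge0$.

*Step 2: the initial configuration.* The empirical measure of the regular grid with $n^d$ points has Fourier coefficients $\mathbf 1_{k\in n\mathbb Z^d}$. It therefore lies within $Cn^{-s}$ of $\mathrm{Leb}$ in $H^{-s}$.

By the Hilbert–Waring theorem, every $N$ is a sum of at most $C(d)$ perfect $d$-th powers. Let $\mathbf x$ list the points of the corresponding grids. Then

$$\delta_N:=\|m_{\mathbf x}-\mathrm{Leb}\|_{-s}\le C\max(N^{-s/d},N^{-1})=o(N^{-\gamma}).$$

Here we used $\gamma<1$ and $s/d>\gamma$. The latter is equivalent to $(2s-d)(s+2)>0$. By (4) and Step 1,

$$U(0,m_{\mathbf x})\ge-o(N^{-\gamma}).$$

*Step 3: the zero control.* Let $t\in[T/2,T]$ and $k\ne0$. The coefficient $\hat\mu^0_t(k)$ is an average of $N$ independent variables of modulus one, each with variance $1-e^{-2|k|^2t}$. Its mean has modulus

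$$e^{-|k|^2t}|\hat m_{\mathbf x}(k)|\le C\delta_N\le CN^{-1/2}.$$

The centered coefficient $\Xi$ satisfies $\mathbb E|\Xi|^2\asymp N^{-1}$ and $\mathbb E|\Xi|^4\le CN^{-2}$. Hölder's inequality gives $\mathbb E|\Xi|\ge(\mathbb E|\Xi|^2)^{3/2}(\mathbb E|\Xi|^4)^{-1/2}$. Also $\mathbb E|\Xi|\le2\mathbb E|\hat\mu^0_t(k)|$. So there is $c_0>0$ such that, uniformly in these $t$ and $k$,

$$c_0N^{-1/2}\le\mathbb E|\hat\mu^0_t(k)|\le CN^{-1/2}.\tag{15}$$

Let $K=N^{1/(2s+d+4)}$ and $\Sigma=\sum_{|k|\le K}|k|^2\asymp K^{d+2}$. Let $\omega_k=\hat\mu^0_t(k)/|\hat\mu^0_t(k)|$, with $\omega_k=1$ if the coefficient vanishes. Consider the real function

$$u(x)=-\tau\sum_{0<|k|\le K}\omega_ke^{\mathrm ik\cdot x},\qquad\tau=c_1N^{-1/2}.$$

It satisfies $\|u\|_{s+2}^2\le C\tau^2K^{2s+d+4}=Cc_1^2$. Fix $c_1\in(0,c_0/4]$ small enough that this is at most 1.

The Fourier coefficients of $|Du|^2$ vanish for $|k|>2K$, and they are bounded by $\|Du\|_0^2=\tau^2\Sigma$. Using $u$ in the definition of $F$ gives

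$$F(\mu^0_t)\le\tau^2\Sigma\sum_{|k|\le2K}|\hat\mu^0_t(k)|-\tau\sum_{|k|\le K}|k|^2|\hat\mu^0_t(k)|.$$

Since $K^dN^{-1/2}\to0$, estimate (15) yields, for large $N$,

$$\mathbb EF(\mu^0_t)\le\Sigma\,\big(2\tau^2-c_0\tau N^{-1/2}\big)\le-\frac{c_0c_1\Sigma}{2N}.$$

Integrate over $[T/2,T]$, and use $F\le0$ on $[0,T/2]$. This gives $V^N(0,\mathbf x)\le-c_2N^{-\gamma}$ for some $c_2>0$. Together with Step 2, this proves (b). ∎
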